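\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{teo}[lemma]{Theorem}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A diffusive bound for bounded disorder]{A diffusive upper bound
for the Anderson model with uniformly distributed potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A particle in the Anderson model on $\mathbb Z^d$ is expected to be either localized or diffusive. In both cases its mean square displacement should satisfy
\[
 M(t)\le C\,t \quad\text{for all } t>0. \leqno{(*)}
\]
We prove $(*)$ for the uniformly distributed potential, in every dimension $d\ge2$ and at every positive disorder, with no energy cut-off and no averaging in time. We also prove that the Kubo--Greenwood conductivity is finite (Theorems 10 and 11). The proof covers many other bounded potentials, and the Gaussian one.

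The main device is a rare resonant cavity, in which a bounded random variable acts almost exactly as an absorbing site.
\end{abstract}

\maketitle

0. Anderson's model \cite{An} of an electron in a disordered solid is the operator in $\ell^2(\mathbb Z^d)$
\begin{equation}\label{H}
 H=H_0+V,\qquad (H_0\psi)(x)=\sum_{y\sim x}\psi(y),
\end{equation}
where the $V_x$ are independent and have a common density $\rho$. We assume that $d\ge2$, that $\rho$ is lower semicontinuous, and that
\begin{equation}\label{rho}
 \rho(v)\le C/(1+v^2).
\end{equation}
The main example is the uniform density on an open interval of any length. Put
\begin{align}
 M(t)&=\sum_x|x|^2\,\E|\langle\delta_x,e^{-itH}\delta_0\rangle|^2,\label{M}\\
 \sigma(E,\eta)&=\eta^2\sum_x|x|^2\,\E|\langle\delta_x,(H-E-i\eta)^{-1}\delta_0\rangle|^2 .\label{sigma}
\end{align}
Up to a constant factor, \eqref{sigma} is the Kubo--Greenwood conductivity at energy $E$ with regularization $\eta$.

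For any potential $M(t)\le Ct^2$. Scaling theory \cite{AALR} predicts $M(t)\sim Dt$ for $d\ge3$ and weak disorder, and this is one of Simon's problems \cite{Si}. At large disorder $M$ is bounded \cite{AM,St}. At weak disorder, diffusion was derived in \cite{ESY,BDH} up to times that are a power of the inverse disorder; see \cite{YY} for an account of the recent progress. For the uniform law, the preprints \cite{O2,O1} report pure point spectrum for $d=2$, and an interval of absolutely continuous spectrum for $d\ge3$ and weak disorder. Closest to our subject is the preprint of Gao \cite{Ga}. It proposes a proof of diffusion and of finite conductivity for $d=3$ and weak disorder, in an energy interval near the lower edge of the free band. None of these preprints is used below.

We prove the upper half of the prediction for all energies and all disorder strengths: $\sigma(E,\eta)$ stays bounded as $\eta\to0$ (Theorem~\ref{T1}), and $M(t)\le Ct$ (Theorem~\ref{T2}). The geometry of $\mathbb Z^d$ matters here, since on a tree the motion at weak disorder is ballistic \cite{Kl,AW}.

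We begin with a medium in which most sites absorb, and replace the absorbers one by one with real random values. By Sect.~1, a replacement costs nothing if the new value has the Cauchy law. A bounded law has no Cauchy component, so the tails must be cut off. In Sects.~2--5 we find configurations of the potential, of size $L$, in which the relative cost of this cut is $e^{-cL}$. These costs are summed over $L=2^jL_0$ in Sect.~6.

\medskip
1. Let $\mathcal U=\{\rho>0\}+(-2d,2d)$. This open set is dense in the spectrum of $H$. Fix $E\in\mathcal U$. After adding the same constant to $V$ and $E$, we have
\begin{equation}\label{norm}
 E=2d\cos\kappa,\quad \kappa\in(0,\pi)\setminus\{\tfrac\pi2\},\qquad
 \rho\ge\rho_0>0\ \text{ on }[-2\lambda,2\lambda]
\end{equation}
with some $0<\lambda<1$. Put $J=[-\lambda,\lambda]$. For nearby energies we change the added constant and keep $\kappa,\lambda,\rho_0$, so all estimates will be locally uniform in $E$. Constants $c,C>0$ do not depend on $\eta\in(0,1]$, on the volume, or on the scale $L$. In a power $L^C$ the exponent depends only on $d$.

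Until the end of Sect.~6 we work on a large torus $\Lambda=(\mathbb Z/\ell\mathbb Z)^d$. Let $\phi_1,\dots,\phi_{2d}$ be the functions $\frac{\ell}{2\pi}\cos\frac{2\pi x_i}\ell$ and $\frac{\ell}{2\pi}\sin\frac{2\pi x_i}\ell$, and let $\dd(x,z)=|\phi(x)-\phi(z)|$. This metric is at most the Euclidean one and tends to it as $\ell\to\infty$. We write $\|\cdot\|_Z$ for the norm of $\ell^2(Z)$.

For a complex potential $w$ with $\Gamma:=-\Im w\ge\eta$ put
\[
 \cH=H_0+w-E,\qquad G=\cH^{-1}=G^T,
\]
\[
 Y_x=\sum_z\Gamma_z\,\dd(x,z)^2|G_{xz}|^2,\qquad F=\sum_x\Gamma_xY_x .
\]
For $w=V-i\eta$, the number $\E F/|\Lambda|$ is the finite-volume version of \eqref{sigma}.

Since $G^*\Gamma G=\Im G$, the matrix $1+2iW^TGW$ is unitary whenever $W$ is real and $WW^T=\Gamma$. In particular,
\begin{equation}\label{ward}
 \|\Gamma^{1/2}G\Gamma^{1/2}\|\le1 .
\end{equation}
From $[\phi_i,G]=G[H_0,\phi_i]G$ we get the rough bound
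\begin{equation}\label{rough}
 Y_x\le C\eta^{-3}.
\end{equation}

Each entry of $G$ is a fractional linear function of $w_y$. We have $G_{yy}=1/(w_y-\Sigma)$ with $\Im\Sigma\ge0$, no entry has a pole other than $\Sigma$, and
\begin{equation}\label{der}
 \partial G_{xz}/\partial w_y=-G_{xy}G_{yz}.
\end{equation}
Let $\Gamma_0\ge\gamma$, $y\ne0$ and $w_y=v-i\eta$, $v\in\mathbb R$. Then $G_{00}$ is constant, or runs once over a circle lying in the disc of radius $1/\gamma$. The part of a circle inside a disc of radius $R$ has length at most $2\pi R$. Hence, by \eqref{der},
\begin{equation}\label{circle}
 \int|G_{0y}|^2dv\le\frac{2\pi}\gamma,\qquad
 \int\frac{|G_{0y}|^2\,dv}{1+|G_{00}|}\le C\log\Big(2+\frac1\gamma\Big).
\end{equation}

We call $x$ an \emph{absorber} with parameters $(v_0,\gamma)$ if $w_x=v_0-i\gamma-i\eta$. Let $G^v$ and $F^v$ correspond to the potential in which this value is replaced by $v-i\eta$. Put $\Gamma'=\Gamma-\gamma1_{\{x\}}$ and
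\[
 S=1+2i\Gamma'^{1/2}G\Gamma'^{1/2},\quad
 u=2i\sqrt\gamma\,\Gamma'^{1/2}G\delta_x,\quad r=1+2i\gamma G_{xx}.
\]
The symmetric matrix $\left(\begin{smallmatrix}S&u\\u^T&r\end{smallmatrix}\right)$ is unitary. Therefore
\begin{equation}\label{unit}
 \|S\|\le1,\qquad \|u\|^2=1-|r|^2>0,\qquad \bar Su=-r\bar u .
\end{equation}
The rank one perturbation formula reads
\begin{equation}\label{rank}
 G^v_{yz}=G_{yz}+2i\gamma b\,G_{yx}G_{xz},\qquad
 b=\frac{\zeta}{1-r\zeta},\quad \zeta=\frac{v-v_0+i\gamma}{v-v_0-i\gamma}.
\end{equation}
Thus the replacement turns $S$ into $S+b\,uu^T$. We will also need the Poisson kernel
\begin{equation}\label{Pi}
 \Pi=(1-|r|^2)|b|^2=1+2\Re(rb).
\end{equation}

Lloyd \cite{Ll} observed that a Cauchy average of $G^v$ equals $G$. The view of an absorber as a scattering channel comes from the theory of voltage probes \cite{Bu,BB}. We need an inequality for the quadratic quantity $F$, with an error term for the missing tails. Put $\gamma_0=4d$.

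\begin{lemma}\label{L1}
Let $\gamma\le\gamma_0$, let $\chi\ge0$ be Lipschitz with compact support, and let
\begin{equation}\label{f}
 f(v)=\frac{\gamma\,\chi(v-v_0)}{\pi((v-v_0)^2+\gamma^2)}
\end{equation}
be a probability density. Suppose that $\gamma=\gamma_0$, or that $\chi$ is constant in a neighborhood of $0$. Then
\begin{equation}\label{cost}
 \int F^vf(v)\,dv\le F+\frac{C\gamma Y_x}{1+|G_{xx}|}.
\end{equation}
Here $C$ depends on $\chi$ only through its support, its Lipschitz constant and that neighborhood.
\end{lemma}

\begin{proof}
Let $X$ be multiplication by $\phi_i-\phi_i(x)$. In Hilbert--Schmidt norms, the function $\phi_i$ contributes $\|[X,S]\|^2+2\|Xu\|^2$ to $4F$, and $\|[X,S+buu^T]\|^2$ to $4F^v$. Put $K=(Xu)^T\bar S(Xu)$. By \eqref{unit},
\begin{align*}
 \sum_{y,z}(X_y-X_z)^2\bar S_{yz}u_yu_z&=-2r\|Xu\|^2-2K,\\
 \sum_{y,z}(X_y-X_z)^2|u_yu_z|^2&=2\|Xu\|^2\|u\|^2-2\langle u,Xu\rangle^2 .
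\end{align*}
Drop the last square and use \eqref{Pi}. The terms with $rb$ cancel, and
\[
 \|[X,S+buu^T]\|^2\le\|[X,S]\|^2+2\|Xu\|^2-4\Re(bK).
\]
Here $|K|\le\|Xu\|^2$, and the sum of $\|Xu\|^2$ over $i$ is $4\gamma Y_x$. It remains to show that $|\int bf\,dv|\le C\min(1,|G_{xx}|^{-1})$.

Take $v_0=0$ and write $G_{xx}=-1/(s+i\gamma)$, where $\Im s>0$. Then
\[
 \int bf\,dv=\frac{s+i\gamma}{2\pi i}\int\frac{\chi(v)\,dv}{(v-i\gamma)(v-s)} .
\]
The Cauchy integral of a Lipschitz function which is $O(1/(1+|v|))$ is bounded in the upper half-plane. For large $|s|$, apply this to $\chi(v)(s+i\gamma)/(v-s)$; the bound is $C$. For the remaining $s$, note that the integral vanishes if $\chi$ is replaced by a constant. So we may apply the same fact to $(\chi(v)-\chi(0))/(v-i\gamma)$, which is uniformly Lipschitz under either hypothesis. The bound is then $C|s+i\gamma|$.
\end{proof}

2. An absorber with parameters $(E,\gamma_0)$ is called \emph{black}. A superscript $Z\subset\Lambda$ means that all sites of $Z$ have been made black and nothing else has been changed. By \eqref{ward}, the $Z\times Z$ block of $G^Z$ has norm at most $1/\gamma_0$. Fix a site $z$ and put
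\[
 \psi=G\delta_z,\qquad\psi^Z=G^Z\delta_z,\qquad N_Z=\|\psi^Z\|_Z^2 .
\]
The number $N_Z$ measures the field that arrives at $Z$ from $z$. It does not depend on the potential in $Z$.

A family of sites is \emph{regular} if $w_y=V_y-i\eta$ on it, with independent $V_y$ whose densities are at most $2\rho$. In this section $\E$ averages over regular sites, and the rest of $w$ is arbitrary and fixed.

\begin{lemma}\label{L2}
If $0\in Z$ and $Z\setminus\{0\}$ is regular, then $\E N_{\{0\}}\le C|Z|N_Z$. If $Z$ is regular, then
\[
 N_Z\le C|Z|^6\sum_{y\in Z}\E N_{\{y\}} .
\]
\end{lemma}

\begin{proof}
We have $\psi^{\{0\}}=\psi^Z+G^{\{0\}}(w^Z-w^{\{0\}})\psi^Z$. By \eqref{rho} and \eqref{circle}, $\E|(w^Z_y-w_y)G_{0y}^{\{0\}}|^2\le C$ for $y\in Z\setminus\{0\}$. The Cauchy--Schwarz inequality gives the first claim.

For the second claim use
\[
 \psi^Z=\psi+G^Z(w-w^Z)\psi,\qquad
 \psi(y)=\big(1+(w_y^Z-w_y)G_{yy}\big)\psi^{\{y\}}(y).
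\]
With probability at least $1/2$, all $|V_y|$ and $|G_{yy}|$, $y\in Z$, are at most $C|Z|$. On this event $N_Z\le C|Z|^6\sum N_{\{y\}}$, and the left side is not random.
\end{proof}

The next lemma says that the weight $N_B$ cannot be concentrated on a very narrow resonance just outside $B$.

\begin{lemma}\label{L3}
Let $y\notin B$ have a neighbor $x\in B$. Let $Z=B\cup\{y':|y'-y|_\infty\le2\}$, and let $Z\setminus B$ be regular. Suppose that every $V_y$-section of an event $\mathcal E$ has Lebesgue measure at most $s$. Then
\[
 \E[N_B;\mathcal E]\le Cs^{1/4}N_Z .
\]
\end{lemma}

\begin{proof}
Let $B\subset Z_1\subsetneq Z_2=Z_1\cup\{y'\}\subset Z$. Apply \eqref{rank} to the absorber $y'$ of $G^{Z_2}$. By \eqref{rho}, the law of $\zeta$ is at most a constant times the Haar measure $d\zeta$ of the unit circle. By \eqref{unit}, $4\gamma_0^2\|G^{Z_2}\delta_{y'}\|_{Z_1}^2\le1-|r|^2$. Hence
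\begin{equation}\label{step}
 N_{Z_1}\le2(1+\Pi)N_{Z_2}.
\end{equation}

Further, $G^{Z_1}_{xy}=g_0+g_1b$ with $g_0=G_{xy}^{Z_2}$. We claim that
\begin{equation}\label{neg}
 \int|g_0+g_1b|^{-1/2}(1+\Pi)\,d\zeta\le C|g_0|^{-1/2}.
\end{equation}
We use the elementary bound $\int|c_0+c_1\zeta|^{-1/2}d\zeta\le C(|c_0|+|c_1|)^{-1/2}$. For the term $1$, note that $2|g_0+g_1b|\ge|g_0+(g_1-rg_0)\zeta|$. For the term $\Pi$, substitute $\zeta'=(\zeta-\bar r)/(1-r\zeta)$. Then $\Pi\,d\zeta=d\zeta'$ and $b=(\zeta'+\bar r)/(1-|r|^2)$. So $g_0+g_1b=c_0+c_1\zeta'$ with $|c_0|+|c_1|\ge|g_0|$. This proves \eqref{neg}. Together with \eqref{step} it gives
\begin{equation}\label{iter}
 \E_{V_{y'}}\big[N_{Z_1}|G_{xy}^{Z_1}|^{-1/2}\big]\le CN_{Z_2}|G_{xy}^{Z_2}|^{-1/2}.
\end{equation}

Start with $Z_1=B$ and $y'=y$. Here $\Pi\le4/(1-|r|^2)\le|g_0|^{-2}$ and $|g_0|\le1$. By \eqref{step},
\[
 \E_{V_y}[N_B;\mathcal E]\le CN_{Z_2}\min(1,s|g_0|^{-2})\le Cs^{1/4}N_{Z_2}|g_0|^{-1/2}.
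\]
Add the other sites of $Z$, at most $5^d$ of them, by means of \eqref{iter}. It remains to see that $|G^Z_{xy}|\ge c$. The equations for $G^Z$ at $x$ and at $y$ give
\[
 (\gamma_0+\eta)^2G^Z_{xy}=1-\sum_{x'\sim x,\ y'\sim y}G^Z_{x'y'} .
\]
All sites in the sum are black, so its modulus is at most $2d/\gamma_0=1/2$.
\end{proof}

3. The cavity is built around an embedded eigenfunction, of the kind first found by von Neumann and Wigner \cite{NW}. The following lemma is proved in the Appendix.

\begin{lemma}\label{L4}
There are real functions $U,\Phi$ on $\mathbb Z^d$ such that $|U|\le\lambda/2$, $U(0)=0$, $\Phi(0)=1$, $|\Phi(x)|\le Ce^{-c|x|}$ and $(H_0+U-E)\Phi=0$.
\end{lemma}

For a large integer $L$, and $\ell>100L$, put
\[
 B=\{|y|_\infty\le3L\},\qquad A=\{L+2\le|y|_\infty\le3L\}.
\]
Let $A^+$ consist of $A$ and all its neighbors. Put
\[
 \delta=e^{-L^2},\qquad a=L^{-\alpha},
\]
where $\alpha=\alpha(d)$ is large enough for Lemma~\ref{L6} and Proposition~\ref{P9} below. A real potential $V$ has the \emph{$L$-pattern} if
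\begin{equation}\label{pattern}
 \begin{aligned}
 |V_y-U(y)|&\le\delta&&\text{for }0<|y|_\infty\le L,\\
 |V_y|&\le a&&\text{for }L<|y|_\infty\le3L .
 \end{aligned}
\end{equation}
We say that $w$ has a \emph{cavity} if $\eta\le\delta$, if $w=V-i\eta$ on $B\setminus\{0\}$ with $V$ as in \eqref{pattern}, and if the origin is an absorber with the parameters of the next proposition. Nothing is assumed outside $B$.

\begin{prop}\label{P5}
There are parameters $v_0=v(L)$ and $\gamma=\gamma(L)$, with
\[
 |v_0|\le e^{-cL},\qquad e^{-CL}\le\gamma\le e^{-cL},
\]
such that every $w$ with a cavity satisfies
\begin{equation}\label{rad}
 \gamma\|G\delta_0\|_A^2\ge c .
\end{equation}
\end{prop}

\begin{proof}
Let $A_0=\{L+2\le|y|_\infty\le L+3\}$. Consider all complex functions $\xi$ on $\{|y|_\infty\le L+3\}$ such that $\xi(0)=1$ and
\[
 (H_0+W-E)\xi=0\quad\text{on }\{|y|_\infty\le L+2\}
\]
for some complex $W$ with $|W-U|\le2\delta$ on $0<|y|_\infty\le L$ and $|W|\le1$ on $L<|y|_\infty\le L+2$. The value $W(0)=:v_\xi$ is not restricted. This class contains $\Phi$, with $v_\Phi=0$, and it is closed under conjugation.

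If $|y|_\infty\le L+1$ and $\pm y_i\ge0$, the equation at $y\pm e_i$ expresses $\xi(y)$ through values with larger $\pm y_i$. The equation at the origin is never used in this way. One step, and then induction on $|y_1|$, give
\begin{equation}\label{UC}
 \|\xi\|_{\{|y|_\infty=L+1\}}\le C\|\xi\|_{A_0},\qquad\max|\xi|\le e^{CL}\|\xi\|_{A_0}.
\end{equation}
Let $\beta$ be the infimum of $\|\xi\|_{A_0}$ over the class. By \eqref{UC} and Lemma~\ref{L4}, $e^{-CL}\le\beta\le e^{-cL}$.

For two members $\xi,\xi'$, Green's formula equates $\sum(W-W')\xi\xi'$ with a sum of boundary terms on $A_0$. Since $\delta e^{CL}\le1$, we get from \eqref{UC}
\begin{equation}\label{green}
 |v_\xi-v_{\xi'}|\le C\|\xi\|_{A_0}\|\xi'\|_{A_0}.
\end{equation}
Choose $\xi'$ with $\|\xi'\|_{A_0}\le2\beta$, and put $v_0=\Re v_{\xi'}$, $\gamma=\beta^2$. Taking $\xi=\Phi$ and $\xi=\bar\xi'$ in \eqref{green}, we obtain $|v_0|\le e^{-cL}$ and $|\Im v_{\xi'}|\le C\beta^2$.

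Now let $w$ have a cavity. Then $\xi=G\delta_0/G_{00}$ belongs to the class, and $v_\xi=w_0-1/G_{00}$. Since $\|\xi\|_{A_0}\ge\beta$ and $\eta\le\beta^2$,
\[
 |G_{00}|^{-1}\le|w_0-v_{\xi'}|+|v_{\xi'}-v_\xi|\le C\beta\|\xi\|_{A_0}.
\]
Multiplication by $|G_{00}|$ gives \eqref{rad}.
\end{proof}

4. By \eqref{rad} the cavity radiates to some point of $A$. We show that it radiates to all of them if
\begin{equation}\label{good}
 |G_{0y}G_{yy'}|\le a^{-3/2}|G_{0y'}|
\end{equation}
for the relevant $y,y'$. By \eqref{der}, inequality \eqref{good} can fail only when $w_y$ is within $2a^{3/2}$ of the zero or the pole of $G_{0y'}$. So it fails on a set of $V_y$ of measure at most $8a^{3/2}$.

\begin{lemma}\label{L6}
Let $w$ have a cavity, and let \eqref{good} hold for all $y,y'\in A^+$. Then $m(y)=|G_{0y}|$ satisfies
\[
 \min_Am\ge e^{-CL^{3/4}\log L}\max_Am .
\]
\end{lemma}

\begin{proof}
For $\tau>0$ let $\theta$ be the indicator of $\{m\ge\tau\}$, and put $Q=a^{-2}$. The entry $[G,\theta]_{yy'}$ vanishes unless $m(y)$ and $m(y')$ lie on different sides of $\tau$. By \eqref{good} and the symmetry of $G$, we have for $y,y'\in A^+$
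\begin{equation}\label{comm}
 |[G,\theta]_{yy'}|\le
 \begin{cases}
 a^{-3/2}&\text{always},\\
 a^{1/2}&\text{if $m(y)$ or $m(y')$ is outside }(\tau/Q,\tau Q).
 \end{cases}
\end{equation}
We compare this with the identity
\begin{equation}\label{id}
 \cH[G,\theta]\cH=[\theta,H_0].
\end{equation}

First let $y\sim y'$ be in $A$, and suppose that $m(y')<Q^{-10d}m(y)$. These two sites and their neighbors carry at most $4d$ values of $m$. So we can choose $\tau$ between $m(y')$ and $m(y)$ with none of these values in $(\tau/Q,\tau Q)$. Then the $(y,y')$ entry of \eqref{id} is $O(a^{1/2})$ on the left and $\pm1$ on the right, which is impossible. Hence
\begin{equation}\label{lip}
 m(y')\ge e^{-C\log L}m(y)\qquad\text{for }y\sim y'\text{ in }A .
\end{equation}

Along a path of length $L$ this loses too much, so we make longer steps with a beam. Let $D=\lfloor L^{3/4}\rfloor$ and $\omega\in\{\pm1\}^d$, and let the cube of radius $2D$ about $y$ lie in $A$. The symbol $\varepsilon(p)=2\sum\cos p_i$ of $H_0$ has the value $E$ and the gradient $2\omega\sin\kappa$ at $p_0=-\kappa\omega$. Define $g$ on $\mathbb Z^d$ by
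\[
 \hat g(p)=e^{-ip\cdot y}D^{d/4}\chi_1\big(\sqrt D\,(p-p_0)\big),
\]
where $\chi_1$ is a fixed smooth bump with $\chi_1(0)=1$. Put
\[
 g_s=e^{-is(H_0-E)}g,\qquad T=\frac D{2\sin\kappa},\qquad h=\int_0^Tg_s\,ds .
\]
Then
\begin{equation}\label{beam}
 (H_0-E)h=i(g_T-g_0).
\end{equation}
Integration by parts in $p$ gives, for every $n$,
\[
 |g_s(x)|\le C_n\big(1+D^{-1/2}|x-y-2s\omega\sin\kappa|\big)^{-n},\qquad 0\le s\le T,
\]
and $|\langle g,g_s\rangle|\le C_n(\sqrt D/|s|)^n$ for all $s$. Thus, up to errors smaller than any power of $1/L$, the function $h$ is supported in our cube, and $g_0,g_T$ are supported in the balls $O_1,O_2$ of radius $L^{1/2}$ about $y$ and $y+D\omega$. We omit such errors. Moreover,
\[
 2\Re\langle h,g\rangle=\int_{-\infty}^\infty\langle g,g_s\rangle\,ds
 =c\int_{\varepsilon=E}\frac{|\hat g|^2}{|\nabla\varepsilon|}\ge c .
\]

Suppose that $\min_{O_1}m>Q^2\max_{O_2}m$. Choose $\tau$ with $m\ge\tau Q$ on $O_1$ and $m\le\tau/Q$ on $O_2$. By \eqref{beam},
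\[
 |\langle h,[\theta,H_0]h\rangle|=2|\Im\langle h,\theta(H_0-E)h\rangle|=2\Re\langle h,g\rangle\ge c .
\]
On the other hand, $\cH h$ and $\cH^*h$ differ from \eqref{beam} by $wh$ and $\bar wh$, and $|w|\le2a$ on $A$. So \eqref{comm} gives
\[
 |\langle\cH^*h,[G,\theta]\cH h\rangle|\le L^C(a^{1/2}+a^2a^{-3/2}).
\]
For large $\alpha$ this contradicts \eqref{id}. Applying \eqref{lip} inside $O_1$ and $O_2$, we conclude that
\[
 m(y+D\omega)\ge e^{-CL^{1/2}\log L}m(y).
\]

Each vector $\pm2De_i$ is a sum of two vectors $D\omega$. Since $d\ge2$, any two points of $A$ can be joined by $CL/D$ such steps and $CD$ unit steps inside $A$. The product of the estimates proves the lemma.
\end{proof}

\begin{prop}\label{P7}
Let $w$ have a cavity and let $z\notin B$. Then
\begin{equation}\label{up}
 |G_{0z}|^2\le C\|G\delta_0\|_A^2\,N_B .
\end{equation}
If \eqref{good} holds for all $y\in A^+$ and $y'\in A^+\cup\{z\}$, then
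\begin{equation}\label{low}
 \gamma|G_{0z}|^2\ge e^{-L^{4/5}}N_B .
\end{equation}
\end{prop}

\begin{proof}
Let $\theta$ now be the indicator of $\{|y|_\infty\ge L+3\}$. Then $\cH\theta\psi^B-\delta_z$ is supported in $A$ and has norm at most $C\|\psi^B\|_A$. Apply $G$ and evaluate at $0$ to get \eqref{up}.

In the same way, $\cH^B\theta\psi-\delta_z$ is supported in $A$ and has norm at most $C\|\psi\|_A$. Applying $G^B$, we get $N_B\le C\|\psi\|_A^2$. By \eqref{good},
\[
 |G_{0z}|\ge a^{3/2}\,\min_Am\ \max_A|\psi| .
\]
Now \eqref{low} follows from \eqref{rad} and Lemma~\ref{L6}.
\end{proof}

5. We pass to the random medium. Let $L_j=2^jL_0$, where $L_0$ is a large constant, and let $n$ be the largest integer with $\eta\le e^{-L_n^2}$. By \eqref{rough} we may assume that $n\ge1$.

An absorber of \emph{level} $0$ is a black one. An absorber of level $j\ge1$ has the parameters $v(L_j)$ and $\gamma_j=\gamma(L_j)$. For $j\ge1$ let $f_j$ be the density \eqref{f} with these parameters, where $\chi$ is a normalizing constant times a fixed cut-off, equal to $1$ near $0$ and supported in $[-\lambda/2,\lambda/2]$. Then $f_j\le C\gamma_j^{-1}1_J$. We decompose
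\begin{equation}\label{dec}
 \rho=\sum_{j=0}^nq_jf_j+q_{\mathsf c}f_{\mathsf c}+q_{\mathsf r}f_{\mathsf r},
 \qquad q_j=\gamma_j^3\ \text{ for }j\ge1,
\end{equation}
into probability densities as follows.

Since $\rho$ is lower semicontinuous, it has Lipschitz compactly supported minorants of mass close to $1$ that are positive on $J$. Let $q_0f_0$ be such a minorant multiplied by a factor slightly less than $1$, so that $1-q_0$ is below a small constant depending on $d$. The difference $\rho-q_0f_0$ is bounded below on $J$. It therefore contains a fixed multiple of the uniform density $f_{\mathsf c}$ on $J$ and, for large $L_0$, all the terms with $j\ge1$. What is left is $q_{\mathsf r}f_{\mathsf r}$.

According to \eqref{dec}, each site independently receives a label in $\{0,\dots,n,\mathsf c,\mathsf r\}$, and then a value $V_x$ with the density of that label. It also receives an independent number $t_x$, uniform in $[0,1]$.

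Every site with label $0$ is \emph{eligible}. A site $x$ with label $j\ge1$ is eligible if all other sites with $|y-x|_\infty\le3L_j$ have label $\mathsf c$ and $V$ has the $L_j$-pattern about $x$. Let $p_j$ be the probability that the origin has label $j$ and is eligible. Then
\begin{equation}\label{p}
 e^{-CL_j^{d+2}}\le p_j\le e^{-cL_j},\qquad j\ge1 .
\end{equation}

For $0\le k\le n$ and $0\le t\le1$ we define the \emph{medium $(k,t)$}. A site is \emph{active} if its label is a number greater than $k$, or if its label is $k$ and $t_x\le t$. Every site that is both active and eligible is made an absorber of its level. At all other sites $w_x=V_x-i\eta$. Each medium is translation invariant. The media $(k,0)$ and $(k+1,1)$ coincide, and $(n,0)$ is the Anderson model.

Let $\E_j$ be the expectation in a given medium under the condition that the origin has label $j$ and is eligible, with $w_0$ set to the absorbing value. Put
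\[
 I_j=\E_j[\gamma_jY_0],\qquad \cI=1+\E\,Y_0^{\{0\}} .
\]
For the rest of this section either $k\ge1$, or $k=0$ and $t\le\gamma_1$. Let $\cC$ be the event that, for every $i\ge k$, there is no active site $x$ with label $i$ and $0<|x|_\infty\le12L_i$. Its probability is at least $1/2$, also under $\E_j$.

\begin{lemma}\label{L8}
For $1\le j\le n$,
\[
 \E[Y_0^{\{0\}};\cC^c]\le e^{-cL_k}\cI,\qquad
 \E_j[\gamma_jY_0;\cC^c]\le e^{-cL_k}(1+I_j).
\]
\end{lemma}

\begin{proof}
Take $x\ne0$ and fix the variables at all other sites. For the second inequality we need only $|x|_\infty>3L_j$, so the condition in $\E_j$ does not involve $x$. As long as the label of $x$ is not $\mathsf c$, the variables at $x$ affect no value of $w$ except $w_x$.

Let $g(w_x)=(c_0+c_1w_x)/(w_x-\Sigma)$ be an entry of the Green function, and let $w^*$ be the absorbing value of level $i$. Then $|w^*-\Sigma|\ge\gamma_i$, and therefore $|v-i\eta-\Sigma|\le C\gamma_i^{-1}|w^*-\Sigma|$ for $v\in J$. Hence
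\[
 |g(w^*)|^2\le C\gamma_i^{-2}\int_J|g(v-i\eta)|^2dv .
\]
The same bound holds for $\int|g(v-i\eta)|^2f_i(v)\,dv$ if $i\ge1$; this covers an active site that is not eligible. On the event that $x$ has label $0$ and is inactive, $V_x$ has a (non-normalized) density at least $c$ on $J$.

Apply this to $G_{0z}$ for each $z\ne x$. By \eqref{ward}, the term $z=x$ of $\Gamma_0Y_0$ is at most $\dd(0,x)^2$. The site $x$ is active with label $i$ with probability at most $\gamma_i^3$, or at most $\gamma_1$ if $i=0$. So the part of the mean of $\Gamma_0Y_0$ coming from this event is at most $Ce^{-cL_i}$ times the sum of the whole mean and $\dd(0,x)^2$. Sum over $|x|_\infty\le12L_i$ and $i\ge k$.
\end{proof}

\begin{prop}\label{P9}
Let $j\in\{k,k+1\}$, $1\le j\le n$ and $L=L_j$. Then
\begin{equation}\label{cheap}
 \E_j\frac{\gamma_jY_0}{1+|G_{00}|}\le CL^2+e^{-cL}\cI
\end{equation}
and
\begin{equation}\label{obs}
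 \cI\le e^{2L^{4/5}}(1+I_j).
\end{equation}
\end{prop}

\begin{proof}
Condition on $\cC$. The sites remain independent, and those with $0<|y|_\infty\le4L$ are regular. The pattern box of an active site $x\ne0$ does not meet $\{|y|_\infty\le4L\}$, because $3L_i+4L<12L_i$. So the variables in this box do not affect $w$ outside it.

For a random function $g$ of $z$ put
\[
 [g]=\E\Big(\sum_{z\notin B}\Gamma_z\,\dd(0,z)^2g(z)\ \Big|\ \cC\Big),
\]
and define $[g]_j$ in the same way with $\E_j$. For $Z\supset B$ we have $[N_Z]_j=[N_Z]$. By \eqref{ward}, the sites $z\in B$ contribute at most $CL^2$ to $\Gamma_0Y_0$. Lemma~\ref{L8} and the first part of Lemma~\ref{L2} now give
\begin{equation}\label{a}
 \cI\le CL^d\,(1+[N_B]).
\end{equation}

Next use the second part of Lemma~\ref{L2}, on the event that the origin is inactive as well. Combine it with $\dd(0,z)^2\le2\dd(y,z)^2+CL^2$, with \eqref{ward}, and with the identity $\E Y_y^{\{y\}}=\cI-1$, which follows from translation invariance. We get
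\begin{equation}\label{b}
 [N_Z]\le L^C\cI\qquad\text{for }B\subset Z\subset\{|y|_\infty\le4L\}.
\end{equation}

Under $\E_j$ the potential has a cavity. The variables $V_y$, $y\in A^+\cap B$, are independent and uniform in $[-a,a]$, and $N_B$ does not depend on them. Integrate \eqref{up} with the help of \eqref{circle}, and use \eqref{b}:
\[
 \big[\gamma_j|G_{0z}|^2\big]_j\le\frac{L^C}a\,\cI,\qquad
 \Big[\frac{\gamma_j|G_{0z}|^2}{1+|G_{00}|}\Big]_j\le\frac{L^C\gamma_j}a\,\cI .
\]
The first bound and Lemma~\ref{L8} give $I_j\le L^Ca^{-1}\cI$. The second bound and Lemma~\ref{L8} then give \eqref{cheap}.

To prove \eqref{obs}, let $\mathcal G(z)$ be the event on which \eqref{good} holds for all $y\in A^+$ and $y'\in A^+\cup\{z\}$. Its complement is a union of $CL^{2d}$ events $\mathcal E$. Each of them has $V_y$-sections of measure at most $8a^{3/2}$, for some $y\in A^+$. If $y\in B$, then $[N_B1_{\mathcal E}]_j\le4a^{1/2}[N_B]$. If $y\notin B$, we fix the potential in $B$ and use Lemma~\ref{L3}; this gives $[N_B1_{\mathcal E}]_j\le Ca^{3/8}[N_Z]$. By \eqref{b},
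\[
 [N_B1_{\mathcal G^c}]_j\le L^Ca^{3/8}\cI .
\]
For large $\alpha$, \eqref{a} now implies $[N_B1_{\mathcal G}]_j\ge cL^{-d}\cI-1$. By \eqref{low}, $I_j\ge\frac12e^{-L^{4/5}}[N_B1_{\mathcal G}]_j$. This proves \eqref{obs}.
\end{proof}

6. We are ready to remove the absorbers.

\begin{teo}\label{T1}
Let $d\ge2$, and let $\rho$ be a lower semicontinuous density satisfying \eqref{rho}. Then for every compact $K\subset\mathcal U$
\[
 \sup_{E\in K}\ \sup_{0<\eta\le1}\sigma(E,\eta)<\infty .
\]
\end{teo}

\begin{proof}
Let $h_k(t)=\E F/|\Lambda|=\E[\Gamma_0Y_0]$ in the medium $(k,t)$.

\emph{The initial medium.} In $(0,1)$ all sites with label $0$ are black. Join two neighbors if at least one of them has another label, and let $\mathcal K(x)$ be the resulting cluster of $x$. A tree of such edges with $s$ vertices has at least $(s-1)/2d$ vertices with another label. There are at most $C_d^s$ trees with $s$ vertices through a given site. Since $1-q_0$ is small, $\E|\mathcal K(x)|^2\le C$.

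Let $\tilde\phi_i$ be the average of $\phi_i$ over each cluster, so that $|\phi_i-\tilde\phi_i|(x)\le|\mathcal K(x)|$. With $R=\Gamma^{1/2}G\Gamma^{1/2}$ we have $F=\sum_i\|[\phi_i,R]\|_{HS}^2$ and
\[
 [\phi_i,R]=[\phi_i-\tilde\phi_i,R]+R\,\Gamma^{-1/2}[H_0,\tilde\phi_i]\Gamma^{-1/2}R .
\]
The matrix $[H_0,\tilde\phi_i]$ has entries only between black sites, where $\Gamma\ge1$. By \eqref{ward}, $F\le C\sum_x|\mathcal K(x)|^2$. Thus $h_0(1)\le C$.

\emph{The derivative.} Given the labels and $V$, the eligible sites with label $k$ absorb independently, each with probability $t$. So $h_k$ is a polynomial, and $-h_k'(t)$ is $p_k$ times the $\E_k$-mean of the change of $F$ when the absorber at $0$ is replaced by $V_0-i\eta$. Here $V_0$ has the density $f_k$ and is independent of the rest of $w$. By Lemma~\ref{L1},
\begin{equation}\label{russo}
 -h_k'(t)\le Cp_k\,\E_k\frac{\gamma_kY_0}{1+|G_{00}|}.
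\end{equation}
By the definition of $h_k$,
\begin{equation}\label{share}
 t\,p_kI_k\le h_k(t),\qquad p_{k+1}I_{k+1}\le h_k(t)\quad\text{if }k<n .
\end{equation}

\emph{The stage $k=0$.} Here $-h_0'\le CI_0$. If $t\ge\gamma_1$, then $I_0\le h_0/(\gamma_1q_0)$. If $t\le\gamma_1$, we use $I_0\le C\cI$, then \eqref{obs} with $j=1$, and \eqref{share}. In both cases $-h_0'\le C(L_0)(1+h_0)$. Hence $h_0(0)$ is bounded by a constant.

\emph{The stages $1\le k\le n$.} Let $L=L_k$. By \eqref{obs} with $j=k$ and \eqref{share},
\[
 p_k\cI\le e^{2L^{4/5}}(1+h_k)/t .
\]
We also have $\cI\le e^{CL^{d+2}}(1+h_k)$. For $k<n$ this follows from \eqref{obs} with $j=k+1$, \eqref{p} and \eqref{share}. For $k=n$ it follows from \eqref{rough}, because $\eta>e^{-4L^2}$. Now \eqref{russo}, \eqref{cheap} and \eqref{p} give
\[
 -h_k'(t)\le e^{-cL}\,(1+h_k(t))\,\min\big(1/t,\ e^{CL^{d+2}}\big).
\]
Integration over $0<t<1$ yields
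\[
 \log\frac{1+h_k(0)}{1+h_k(1)}\le CL_k^{d+2}e^{-cL_k}.
\]
The right side is summable in $k$. So $h_n(0)\le C$, uniformly in $\eta$, in large $\ell$, and locally in $E$.

For fixed $\eta$ the entries of the Green function on the torus converge, as $\ell\to\infty$, to those on $\mathbb Z^d$. Fatou's lemma gives $\sigma(E,\eta)\le C$.
\end{proof}

7. It remains to pass from the resolvent to the dynamics.

\begin{teo}\label{T2}
Under the conditions of Theorem~\ref{T1}, suppose that $\{\rho>0\}$ is a bounded interval or the whole line. Then
\[
 M(t)\le C|t|\qquad\text{for all }t\in\mathbb R .
\]
In particular, this holds for the uniform law on any interval and for any Gaussian law.
\end{teo}

\begin{proof}
We use the velocity correlation measure, as in \cite{KLM}. Consider the Hilbert space of covariant random operators $R$ with squared norm $\E\|R\delta_0\|^2$. Left and right multiplication by functions of $H$ commute in this space. Let $X_i$ be the coordinate operators, and let $\nu$ be the sum over $i$ of the joint spectral measures of the vectors $[X_i,H_0]$. Its total mass is $2d$. The Duhamel formula and the resolvent identity give
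\begin{align}
 M(t)&=\int\frac{4\sin^2(t(s-s')/2)}{(s-s')^2}\,d\nu(s,s'),\label{Mnu}\\
 \sigma(E,\eta)&=\int\frac{\eta^2\,d\nu(s,s')}{|s-E-i\eta|^2\,|s'-E-i\eta|^2}.\label{snu}
\end{align}
In particular $M(t)\le2dt^2$, so only large $t$ matter.

Let $K$ be a closed set with $\int\sigma(E,\eta)\,dE\le C$ for all small $\eta$, where the integral is over a fixed neighborhood $K+[-\eta_0,\eta_0]$. Integrating \eqref{snu}, we get
\begin{equation}\label{strip}
 \nu\{s'\in K,\ |s-s'|\le\eta\}\le C\eta .
\end{equation}
Since $\nu$ is finite, this holds for all $\eta>0$. Take $\eta=2^i/|t|$, $i\ge0$, and sum. The part $s'\in K$ of \eqref{Mnu} is then at most $C|t|$.

Suppose that $\{\rho>0\}$ is a bounded interval. Then $\mathcal U$ is the interior of the spectrum. Near its two ends we use band edge localization (\cite{ASFH}; \cite[Sect.~7]{St}): for a bounded density whose support is a compact interval, each end of the spectrum has a neighborhood whose spectral projection $P$ satisfies
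\[
 \E\sup_t|\langle\delta_x,e^{-itH}P\delta_0\rangle|\le Ce^{-c|x|}.
\]
(The upper end reduces to the lower one by conjugation with $(-1)^{x_1+\dots+x_d}$.) The part of \eqref{Mnu} with $s'$ in this neighborhood equals
\[
 \sum_i\E\|X_ie^{-itH}P\delta_0-e^{-itH}X_iP\delta_0\|^2,
\]
which is bounded in $t$. The rest of the spectrum lies in a compact $K\subset\mathcal U$, and Theorem~\ref{T1} applies.

Suppose now that $\rho>0$ everywhere, so that $\mathcal U=\mathbb R$. We check that $K=\mathbb R$ is admissible, by the argument of \cite{AM} for large $|E|$. Let $G=(H-E-i\eta)^{-1}$ and $g(x)=\E|G_{x0}|^{3/4}$. By \eqref{rho}, for large $|E|$ and all $\Sigma\in\mathbb C$,
\[
 \int\frac{|v-E|^{3/4}\rho(v)\,dv}{|v-\Sigma|^{3/4}}
 \ge\frac{c|E|^{3/4}}{(1+|\Sigma|)^{3/4}}
 \ge c'|E|^{3/4}\int\frac{\rho(v)\,dv}{|v-\Sigma|^{3/4}} .
\]
As a function of $V_x$, the entry $G_{x0}$ is a multiple of $1/(V_x-\Sigma)$. So the equation for $G\delta_0$ gives
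\[
 g(x)\le C|E|^{-3/4}\Big(\delta_{x0}+\sum_{y\sim x}g(y)\Big).
\]
The function $g$ is bounded, so this can be iterated. Since $\eta|G_{x0}|\le1$, we obtain $\sigma(E,\eta)\le\sum|x|^2g(x)\le C|E|^{-3/2}$. Together with Theorem~\ref{T1}, this bounds $\int_{\mathbb R}\sigma(E,\eta)\,dE$ uniformly in $\eta\le1$.
\end{proof}

8. Comments and questions.

8.1. Theorem~\ref{T2} is an upper bound only. For $d\ge3$ and weak disorder it has the order predicted by \cite{AALR} and reported in \cite{Ga}. It also holds at a mobility edge, since the proof uses no information on the spectral type inside $\mathcal U$. Our constant is very large, because cavities are rare. For disorder of strength $\lambda\to0$ one expects the Drude value $O(\lambda^{-2})$. Does $M(t)\le C\lambda^{-2}t$ hold for the uniform law at all times?

8.2. The symmetry $G=G^T$ is essential in Lemma~\ref{L1}: it makes the term that we dropped a square. The existence of a density is used throughout. So the proof says nothing about magnetic fields or Bernoulli potentials. Is $(*)$ true in these cases?

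\begin{center}
Appendix\\ An embedded eigenfunction.
\end{center}

We prove Lemma~\ref{L4}. Consider the recursion
\[
 \varphi_{n+1}+\varphi_{n-1}+u_n\varphi_n=2\cos\kappa\ \varphi_n,\quad n\ge1,
 \qquad\varphi_0=1,\quad\varphi_1=\cos\kappa .
\]
Put $\zeta_n=e^{i\kappa}\varphi_n-\varphi_{n-1}$ and $\vartheta_n=\arg\zeta_n$. Then $\zeta_{n+1}=e^{i\kappa}(\zeta_n-u_n\varphi_n)$, and
\[
 \frac{|\zeta_{n+1}|^2}{|\zeta_n|^2}
 =1-u_n\frac{\sin2\vartheta_n}{\sin\kappa}+u_n^2\,\frac{\sin^2\vartheta_n}{\sin^2\kappa}.
\]
Since $2\kappa\notin\pi\mathbb Z$, there is $c_0>0$ such that, for every $\vartheta$, one of the numbers $|\sin2\vartheta|$ and $|\sin2(\vartheta+\kappa)|$ is at least $c_0$.

Fix a small $\epsilon\in(0,\lambda/(2d)]$. Put $u_n=\epsilon\operatorname{sign}\sin2\vartheta_n$ if $|\sin2\vartheta_n|\ge c_0$, and $u_n=0$ otherwise. In the first case $|\zeta_n|$ decreases by a fixed factor. In the second case it does not change, and the next step is of the first kind. Hence $|\varphi_n|\le Ce^{-cn}$.

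Extend $\varphi$ and $u$ evenly to $\mathbb Z$, with $u_0=0$. The recursion then holds for all $n$. The functions
\[
 \Phi(x)=\prod_{i=1}^d\varphi_{x_i},\qquad U(x)=\sum_{i=1}^du_{x_i}
\]
have all the required properties. \qed

\end{document}
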